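# The untwisted ABPS conjecture fails for split p-adic groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Aubert, Baum, Plymen and Solleveld conjectured that every Bernstein component of a quasi-split $p$-adic group is an untwisted extended quotient. We disprove this for split groups over every $p$-adic field with $p$ odd. The counterexamples include $E_8$, simply connected $E_7$ and infinitely many spin groups. In each, a unitary supercuspidal representation of a Levi subgroup induces to twice an irreducible representation. We also give a depth-zero block for which the predicted K-theory is wrong. In the other direction, the cocycles vanish for $E_6$ and for all split almost simple groups of rank at most four.

## 1. Introduction

Let $F$ be a finite extension of $\mathbb Q_p$, with ring of integers $\mathcal O$, uniformizer $\varpi$ and residue field $k$ of order $q$. We often write $G$ for $G(F)$.

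Let $M$ be a Levi subgroup of a connected reductive group $G$, and $\sigma$ a unitary irreducible supercuspidal representation of $M$. We use the following notation.

- $I(\sigma)$ is the normalized parabolic induction of $\sigma$.
- $N_\sigma$ is the stabilizer of $\sigma$ in $N_G(M)$, and $W_\sigma=N_\sigma/M$.
- $T^{\mathfrak s}$ and $W^{\mathfrak s}$ are Bernstein's torus and finite group for $\mathfrak s=[M,\sigma]$.
- $\nu(\sigma)$ is the number of irreducible tempered representations of $G$ with cuspidal support $(M,\sigma\otimes\chi)$ for some positive real unramified character $\chi$.

### The problem

The ABPS conjecture for quasi-split $G$ [ABPS1, §7] asserts that there is a bijection
$$\mu:T^{\mathfrak s}/\!/W^{\mathfrak s}=\{(w,t):wt=t\}/W^{\mathfrak s}\longrightarrow \operatorname{Irr}(G)^{\mathfrak s}$$
with several properties. Among them, $\mu[w,t]$ is tempered exactly when $t$ is unitary, and its cuspidal support is $h(\sqrt q)\,t$ for a cocharacter $h$. These two properties imply
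$$\nu(\sigma)=\#\{\text{conjugacy classes of }W_\sigma\}.\tag{1}$$

For general $G$ the extended quotient must be twisted by 2-cocycles $\natural_\sigma$ of the groups $W_\sigma$. According to [ABPS2, §2.3], these should reflect the inner twist defining $G$, and "should be trivial whenever $G$ is quasi-split".

### Previous results

Solleveld [So1] proved a twisted version of the bijection for all $G$. He left the untwisted problem open: "It is conceivable that the 2-cocycles are always trivial for (quasi-)split reductive $F$-groups, but we would not know how to prove that."

Triviality is known in many cases, including:

- principal series of split groups [Ro, ABPS4];
- generic $\sigma$ (see [Ke] and [Ar, §2]);
- classical and general spin groups [He, AMS];
- $G_2$ [AX].

Nontrivial cocycles are known for non-split inner forms of $\mathrm{SL}_n$ [ABPS3, Example 5.5].

Adler, Fintzen and Ohara [AFO] found a quasi-split group with a Hecke algebra whose presentation needs a nontrivial cocycle on an *infinite* group. In that example $W^{\mathfrak s}$ has order two and acts freely [AuP], so every $\natural_\sigma$ is trivial and (1) holds. I know of no earlier quasi-split counterexample.

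### New results

**Theorem A.** *Let $p$ be odd, and let $G$ be one of the following split simply connected groups:*

- *$E_7$ or $E_8$;*
- *$\mathrm{Spin}_N$ with $N\ge15$ and $N\equiv0,3 \pmod 4$;*
- *$\mathrm{Spin}_{11}$ or $\mathrm{Spin}_{12}$, if $q\equiv3\pmod4$.*

*Then there is a pair $(M,\sigma)$ with $W_\sigma\cong(\mathbb Z/2)^2$ and $I(\sigma)\cong\pi\oplus\pi$, with $\pi$ irreducible. Both $\natural_\sigma$ and the Knapp–Stein cocycle of $\sigma$ are cohomologically nontrivial. Moreover $\nu(\sigma)=1$, whereas (1) predicts $4$.*

With trivial twist, the K-theoretic form of the conjecture [ABPS2, Conjecture 5] predicts $K_*(C_r^*(G)^{\mathfrak s})\cong K^*_{W^{\mathfrak s}}(T^{\mathfrak s}_{\rm cpt})$. This also fails, already in depth zero.

**Theorem B.** *Let $q\ge7$ be odd and let $G$ be the split half-spin group of type $D_6$. There is a depth-zero pair $(M,\sigma)$ with all the properties in Theorem A. For its block,*
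$$\operatorname{rk}K_0(C^*_r(G)^{\mathfrak s})-\operatorname{rk}K_1(C^*_r(G)^{\mathfrak s})=3,$$
*whereas $K^0_{W^{\mathfrak s}}(T^{\mathfrak s}_{\rm cpt})=\mathbb Z^9$ and $K^1_{W^{\mathfrak s}}(T^{\mathfrak s}_{\rm cpt})=0$.*

**Theorem C.** *Let $p$ be arbitrary. Let $G$ be split and almost simple, of type $A_n$, $C_n$, $D_5$ or $E_6$, or of rank at most $4$. Then every $\natural_\sigma$ is a coboundary and (1) holds.*

Most cases of Theorem C are known or easy. The main additional ones are $F_4$ and $\mathrm{Spin}_9$. Together with Theorem A, it gives two sharp statements:

- For odd $p$, among split simply connected exceptional groups, (1) holds exactly for $G_2$, $F_4$ and $E_6$.
- $\mathrm{Spin}_{11}$ has the least possible rank for a split almost simple counterexample.

We give no counterexample for $p=2$. We also do not decide every remaining group, for example adjoint $E_7$.

### Method

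The guiding idea comes from Fujii's parametrization of depth-zero supercuspidal representations [Fu, §§3, 4, 6]. He obtains representations of $G$ from all inner twists $H_\xi$ of a smaller group of equal rank whose class maps to the class of $G$. He then studies extension problems inside $H_\xi$.

A split $G$ thus receives representations from non-split groups $H_\xi$. We take $H$ of type $A_1^n$ and show that the cocycle detects the inner twist of $H$, even though that twist dies in $G$. The underlying sign is the multiplicity two for quaternion algebras found by Labesse and Langlands [LL].

Theorem B uses the action of the fundamental group on a non-special parahoric subgroup, in a way related to the multiplicity-two example of [AP2]. Theorem C uses pinning-preserving lifts, as in [Fu, §5].

## 2. The cocycle

We use two known results.

**(KS)** (Harish-Chandra, Silberger; see [Ar, §2].) Normalized intertwining operators give a projective representation $W_\sigma\to\operatorname{Aut}_G I(\sigma)$. Up to inversion, its class is the obstruction to extending $\sigma$ to $N_\sigma$. The operators attached to a certain subgroup $R_\sigma$ form a basis of $\operatorname{End}_G I(\sigma)$. The restriction $\eta_\sigma$ of the cocycle to $R_\sigma$ is the Knapp–Stein cocycle.

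**(S)** [So1, Theorems B and D]. There is a decomposition $W_\sigma=W'\rtimes R'$, a cocycle $\natural_\sigma$ inflated from $R'$, and a twisted graded Hecke algebra $\mathbb H$. As a vector space, $\mathbb H=\mathbb C[W_\sigma,\natural_\sigma]\otimes S$, where $S$ is a polynomial algebra. Both factors are subalgebras, and so is $S\rtimes\mathbb C[R',\natural_\sigma]$.

Finite length representations with cuspidal support among the positive real twists of $\sigma$ are equivalent to finite dimensional $\mathbb H$-modules with real weights. The equivalence commutes with parabolic induction, so $I(\sigma)$ corresponds to $\operatorname{Ind}_S^{\mathbb H}\mathbb C_0$. Finally,
$$\nu(\sigma)=\#\operatorname{Irr}\mathbb C[W_\sigma,\natural_\sigma].\tag{2}$$

**Proposition 2.1.** *The following are equivalent.*

1. *$\sigma$ extends to $N_\sigma$.*
2. *$\eta_\sigma$ is a coboundary.*
3. *Some constituent of $I(\sigma)$ has multiplicity one.*
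4. *$\natural_\sigma$ is a coboundary.*

*Proof.* A twisted group algebra has a one-dimensional module exactly when its cocycle is a coboundary. So (KS) gives 1 ⇒ 2 ⇒ 3. On a constituent of multiplicity one, the projective representation of $W_\sigma$ acts by scalars. Hence 3 ⇒ 1.

By induction in stages,
$$\operatorname{Ind}_S^{\mathbb H}\mathbb C_0\cong\bigoplus_{\tau\in\operatorname{Irr}\mathbb C[R',\natural_\sigma]}\Big(\operatorname{Ind}_{S\rtimes\mathbb C[R',\natural_\sigma]}^{\mathbb H}\tau\Big)^{\oplus\dim\tau}.$$
If 4 fails, every $\tau$ has dimension at least two, so 3 fails. If 4 holds, this module restricts to the regular representation of $W_\sigma$. The constituent containing the trivial representation of $W_\sigma$ then has multiplicity one. ∎

## 3. Two commuting reflections

Let $\rho$ be a representation of a group and $\chi$ a character. A **$\chi$-operator** on $\rho$ is an invertible operator $U$ with $U\rho(h)=\chi(h)\rho(h)U$ for all $h$. For irreducible $\rho$ it is unique up to a scalar, if it exists.

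Let $G$ be split and almost simple, with split maximal torus $T$. Let $\alpha,\beta$ be orthogonal long roots, where in simply laced type all roots count as long. Put
$$A=\alpha^\vee(\mathbb G_m)\,\beta^\vee(\mathbb G_m),\qquad M=Z_G(A).$$
Assume $A=Z(M)^\circ$. This holds whenever $\alpha,\beta$ belong to a set of $\operatorname{rank}G$ orthogonal roots.

A root orthogonal to a long root is strongly orthogonal to it. Hence the root $\mathrm{SL}_2$'s of $\alpha$ and $\beta$ commute with each other and with $M_{\rm der}$. In particular their standard Weyl elements $n_\alpha,n_\beta$ commute.

The roots $\alpha,\beta$ extend to algebraic characters of $M$, and
$$n_\alpha m n_\alpha^{-1}=m\,\alpha^\vee(\alpha(m))^{-1}\qquad(m\in M).\tag{3}$$
Indeed, both sides are homomorphisms, and they agree on $T$ and on $M_{\rm der}$. The same formula holds for $\beta$.

The only long roots in the span of $\alpha,\beta$ are $\pm\alpha,\pm\beta$. So $N_G(M)/M$ acts faithfully on $\{\pm\alpha^\vee,\pm\beta^\vee\}$.

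**Lemma 3.1.** *Let $a\ne b$ be quadratic characters of $F^\times$. Let $\sigma$ be an irreducible supercuspidal representation of $M$ whose central character $\omega$ satisfies $\omega\circ\alpha^\vee=a$ and $\omega\circ\beta^\vee=b$. Suppose that $\sigma$ has an $(a\circ\alpha)$-operator and a $(b\circ\beta)$-operator which anticommute. Then $(M,\sigma)$ has all the properties in Theorem A.*

*Proof.* The representation $\sigma$ is unitary because $\omega|_A$ is. By (3), conjugation by $n_\alpha$ and $n_\beta$ twists $\sigma$ by $a\circ\alpha$ and $b\circ\beta$ respectively. So the reflections $s_\alpha,s_\beta$ lie in $W_\sigma$. Since $a\ne b$, no element of $W_\sigma$ exchanges $\pm\alpha^\vee$ with $\pm\beta^\vee$. Thus $W_\sigma=\langle s_\alpha,s_\beta\rangle$.

In an extension of $\sigma$ to $N_\sigma$, the commuting elements $n_\alpha,n_\beta$ would act by nonzero multiples of two anticommuting operators. This is impossible, so all four conditions of Proposition 2.1 fail.

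The multiplicities in $I(\sigma)$ are therefore at least two. Their squares sum to $|R_\sigma|\le4$, so $I(\sigma)\cong\pi\oplus\pi$. Likewise $\mathbb C[W_\sigma,\natural_\sigma]\cong M_2(\mathbb C)$, and (2) gives $\nu(\sigma)=1$. ∎

## 4. Proof of Theorem B

### 4.1. The root datum

The roots are $\pm e_i\pm e_j$ with $1\le i<j\le6$. The lattice $X=X^*(T)$ is generated by the roots and $\frac12(e_1+\dots+e_6)$. Put
$$\alpha,\beta=e_1\pm e_2,\qquad\gamma_1,\gamma_2=e_3\pm e_4,\qquad\gamma_3,\gamma_4=e_5\pm e_6.$$
The Levi subgroup $M$ of §3 has type $D_4$.

Pair with the six coroots, in this order, to embed $X$ in $\mathbb Z^6$. The image is generated by $2\mathbb Z^6$ together with $(1,1;1,1,0,0)$, $(0,0;1,1,1,1)$ and $(1,0;1,0,1,0)$. Hence
$$X=\{(s,t;l_1,l_2,l_3,l_4):\ s\equiv l_1+l_4\equiv l_2+l_3,\ \ t\equiv l_1+l_3\equiv l_2+l_4 \pmod 2\}.\tag{4}$$
The projection to $(s,t)$ is onto, so $\alpha^\vee,\beta^\vee$ form a basis of $X_*(A)$.

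Let $x=\frac12\gamma_1^\vee$, a point of the standard apartment. The roots of $M$ that are integral at $x$ are the $\pm\gamma_i$. So $x$ defines a vertex $[x]$ of the reduced building of $M$.

Let $P\subset M$ be its parahoric subgroup, with reductive quotient $\mathsf M$. The Weyl group $W_x$ of $\mathsf M$ consists of the sign changes of the $l_i$. The stabilizer of $\{\pm\gamma_i\}$ in $W(D_4)$ has index three. It equals $W_xV$, where $V$ is the Klein four-group permuting the $l_i$ by double transpositions.

The stabilizer $M_{[x]}$ is generated by $P$ and elements of $N_M(T)$, whose linear parts lie in $W_xV$. The elements with linear part in $W_x$ generate, together with $P$, the normal subgroup
$$J=A(F)P=P\times\langle\alpha^\vee(\varpi),\beta^\vee(\varpi)\rangle.$$

Let $u=(14)(23)\in V$ and $y=\frac12(\alpha^\vee+\gamma_1^\vee-\gamma_4^\vee)$. By (4), $y\in X_*(T)$. Choose $g\in N_M(T)$ acting on the apartment by $v\mapsto uv+y$. Then $gx=x+\frac12\alpha^\vee$. So $g\in M_{[x]}$, and
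$$\alpha(g)\text{ has odd valuation.}\tag{5}$$

### 4.2. The representation

Let $w\in W_x$ change the signs of all four $l_i$. The maximal torus $\mathsf S\subset\mathsf M$ of type $w$ is elliptic. After fixing $\bar k^\times\hookrightarrow\mathbb C^\times$, the character group of $\mathsf S(k)$ is $X/(qw-1)X$. Here
$$(qw-1)(s,t;l)=\big((q-1)s,\,(q-1)t;\,-(q+1)l\big).$$

Take $m=2$ if $q\equiv3\pmod4$, and $m=3$ if $q\equiv1\pmod4$. By (4),
$$\lambda=\Big(0,\tfrac{q-1}2;\ 1,\ m+q+1,\ m,\ 1\Big)\in X.$$

*The class of $\lambda$ has trivial stabilizer in $W_xV$.* Since $q\ge7$, the four residues $\pm1,\pm m$ modulo $q+1$ are distinct. So the stabilizer is contained in $\{1,u\}$. But
$$\lambda-u\lambda=(qw-1)(0,0;0,-1,1,0),$$
and $(0,0;0,-1,1,0)\notin X$. As $qw-1$ is injective on $\mathbb Q^6$, the element $u$ does not fix the class.

On the other hand,
$$\lambda-s_\beta u\lambda=(qw-1)(0,1;0,-1,1,0),\qquad(0,1;0,-1,1,0)\in X.\tag{6}$$

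By [DL, 6.8 and 8.3], the Deligne–Lusztig character $R_{\mathsf S}(\lambda)$ is, up to sign, an irreducible cuspidal representation $\rho$ of $\mathsf M(k)$. It determines the $W_x$-orbit of the class of $\lambda$. Thus the stabilizer of $\rho$ in $M_{[x]}$ is $J$.

For $z=(z_1,z_2)\in(\mathbb C^\times)^2$, extend $\rho$ to a representation $\rho_z$ of $J$ by letting $\alpha^\vee(\varpi)$ and $\beta^\vee(\varpi)$ act by $z_1$ and $z_2$. By Clifford theory and [MP, Proposition 6.6],
$$\sigma_z=\text{c-Ind}_J^M\rho_z$$
is irreducible and supercuspidal. The $\sigma_z$ are all the irreducible representations of $M$ containing $\rho$. They form one orbit under unramified twists, and their central characters distinguish them.

Take $z=(-1,1)$ and $\sigma=\sigma_z$. The first two coordinates of $\lambda$ show that $a=\omega\circ\alpha^\vee$ is the unramified quadratic character and that $b=\omega\circ\beta^\vee$ is a ramified quadratic character.

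Both $\alpha$ and $\beta$ take square values on $A(F)$. Hence $a\circ\alpha$ is trivial on $J$, and $b\circ\beta$ is trivial on $A(F)$. By (6),
$$u\lambda\equiv s_\beta\lambda=\lambda-\tfrac{q-1}2\beta.$$
So there is an invertible operator $U$ with
$$U\rho_z(gjg^{-1})=b(\beta(j))\,\rho_z(j)\,U\qquad(j\in J).$$

Realize $\sigma$ on functions with $f(jh)=\rho_z(j)f(h)$, and define
$$(U_af)(h)=a(\alpha(h))\,f(h),\qquad(U_bf)(h)=b(\beta(h))\,Uf(gh).$$
These are an $(a\circ\alpha)$-operator and a $(b\circ\beta)$-operator. By (5),
$$U_bU_a=a(\alpha(g))\,U_aU_b=-U_aU_b.$$
Lemma 3.1 now gives the first assertion of Theorem B.

### 4.3. The Hecke algebra and K-theory

The characters $a,b$ differ on $\mathcal O^\times$, so $W^{\mathfrak s}=\langle s_\alpha,s_\beta\rangle$. This group acts on $T^{\mathfrak s}=\{\sigma_z\}$ by inverting the two coordinates separately. Since $K_*(C(S^1)\rtimes\mathbb Z/2)=(\mathbb Z^3,0)$, the Künneth formula gives $K^*_{W^{\mathfrak s}}(T^{\mathfrak s}_{\rm cpt})=(\mathbb Z^9,0)$.

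Use $(s,t)=(\alpha,\beta)$ as coordinates on the plane $x+X_*(A)_{\mathbb R}$. The parahoric subgroup of $G$ at a generic point of this plane has reductive quotient $\mathsf M$. The inflation of $\rho$ to it is an $\mathfrak s$-type [Mo2].

We apply Morris's presentation [Mo1, Theorem 7.12]. Let $\Gamma$ be the group of elements of $N_G(M)$ preserving the plane and $\rho$, taken modulo $P$. Then $\Gamma=W_{\rm aff}\rtimes\Omega$, where $W_{\rm aff}$ is generated by the reflections with parameter different from $1$, and $\Omega$ stabilizes one of its chambers. The Hecke algebra is the semidirect product of the Iwahori–Hecke algebra of $W_{\rm aff}$ with a twisted group algebra of $\Omega$.

Here $\Gamma$ is an extension of $W^{\mathfrak s}$ by $J/P$. It is generated by the translations by $2\mathbb Z^2$ together with
$$n_\alpha:(s,t)\mapsto(-s,t),\qquad n_\beta g:(s,t)\mapsto(s+1,-t).$$
This is the wallpaper group $pmg$, whereas the conjectured extended quotient corresponds to $pmm$. The reflections of $\Gamma$ are those in the lines $s\in\mathbb Z$, and they are all conjugate.

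At a generic point of the line $s=0$, the reductive quotient has roots $\pm\gamma_i,\pm\alpha$. Since $\rho$ is trivial on $\alpha^\vee(k^\times)$, its Harish-Chandra induction to this group is $\rho\otimes(1\oplus\mathrm{St})$. The parameter is therefore $q$. So $W_{\rm aff}$ contributes the Iwahori–Hecke algebra $\mathcal H_q$ of $\mathrm{SL}_2(F)$.

The stabilizer of the strip $0<s<1$ is $\Omega=\mathbb Z/2*\mathbb Z/2$. It is generated by
$$(s,t)\mapsto(1-s,-t),\qquad(s,t)\mapsto(1-s,2-t).$$
Both generators exchange the two walls. Every $U(1)$-valued 2-cocycle of this free product is a coboundary. So the Hecke algebra, with its involution and trace, is $\mathcal H_q\rtimes\Omega$.

By [BHK], $C_r^*(G)^{\mathfrak s}$ is Morita equivalent to its completion $\mathcal B\rtimes\Omega$, where $\mathcal B=C^*_r(\mathcal H_q)$. For each free factor of $\Omega$, the algebra $\mathcal B\rtimes\mathbb Z/2$ is the completed Iwahori–Hecke algebra of $\mathrm{PGL}_2(F)$.

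The K-theory of a completed affine Hecke algebra does not depend on $q$ [So2]. At $q=1$ both $\mathcal B$ and $\mathcal B\rtimes\mathbb Z/2$ become $C(S^1)\rtimes\mathbb Z/2$, so both have K-theory $(\mathbb Z^3,0)$. Pimsner's six-term exact sequence [Pi] reads
$$\cdots\to K_i(\mathcal B)\to K_i(\mathcal B\rtimes\mathbb Z/2)^{\oplus2}\to K_i(\mathcal B\rtimes\Omega)\to K_{i-1}(\mathcal B)\to\cdots.$$
It gives the Euler characteristic $3+3-3=3$. ∎

## 5. Proof of Theorem A

Let $p$ be odd and let $G$ be one of the groups in Theorem A. Write
$$Q=\operatorname{Hom}(F^\times,\pm1)=\{1,a,b,ab\},$$
where now $a,b$ are the two ramified quadratic characters. Let $E_a,E_b$ be the corresponding quadratic fields, and $\mathbb D$ the quaternion division algebra. For a quadratic or quaternion algebra $L$, write $\mathrm N$ for its reduced norm and $L^1$ for its norm-one group.

### 5.1. An inner twist inside $G$

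Choose pairwise strongly orthogonal roots $(\gamma_i)_{i\in\mathcal I}$ with $|\mathcal I|=\operatorname{rank}G$, including two long roots $\alpha,\beta$. We also use $\alpha,\beta$ for their indices. Define $M$ as in §3.

These roots give a subgroup $H=\mathrm{SL}_2^{\mathcal I}/C$ of $G$, where
$$C=\Big\{c\in\mathbb F_2^{\mathcal I}:\sum c_i\gamma_i^\vee\in2X_*(T)\Big\}\subset\mu_2^{\mathcal I}.$$
We identify binary words with their supports, and write $C^\perp$ for the dual code.

Let $\xi\in C$ with $\alpha,\beta\notin\xi$. The diagonal $\mathrm{SL}_2$ in the factors indexed by $\xi$ maps to $H\cap M_{\rm der}$ through $\mathrm{PGL}_2$. Push forward the $\mathrm{PGL}_2$-valued Galois cocycle defining $\mathbb D$.

Since $M_{\rm der}$ is simply connected, $H^1(F,M_{\rm der})=1$ by Kneser's theorem. So the resulting cocycle has the form $\tau\mapsto g^{-1}\tau(g)$ with $g\in M_{\rm der}(\bar F)$. Conjugating $H$ by $g$ gives an $F$-subgroup
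$$H_\xi=\Big(\prod_iB_i^1\Big)\Big/C\ \subset\ G,\qquad B_i=\begin{cases}\mathbb D&i\in\xi,\\ M_2(F)&i\notin\xi.\end{cases}$$
The factors at $\alpha$ and $\beta$ are unchanged.

### 5.2. Representations of the factors

Let $\theta$ be the $\frac{q+1}2$-th power of a generator of the character group of $\mathbb F_{q^2}^\times$. Then $\theta^q/\theta$ is the quadratic character, and
$$\theta(-1)=\varepsilon:=(-1)^{(q+1)/2}.$$

Inflate $\theta$ to the index-two subgroup $\varpi^{\mathbb Z}\mathcal O_{\mathbb D}^\times$ of $\mathbb D^\times$, trivially on $\varpi$. Its induction $\delta$ to $\mathbb D^\times$ is irreducible. It is the sum of two lines, on which the subgroup acts by $\theta$ and by $\theta^q=\theta\cdot(a\circ\mathrm N)$.

So $\delta$ has an $(a\circ\mathrm N)$-operator, which exchanges the two lines. Since $ab$ is unramified, $\operatorname{diag}(1,-1)$ is an $(ab\circ\mathrm N)$-operator. Hence *the $(a\circ\mathrm N)$- and $(b\circ\mathrm N)$-operators of $\delta$ anticommute.*

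Let $\delta'$ be the cuspidal representation of $\mathrm{GL}_2(k)$ attached to $\theta$, inflated to $\varpi^{\mathbb Z}\mathrm{GL}_2(\mathcal O)$. It also has an $(a\circ\mathrm N)$-operator. On this group $a\circ\mathrm N=b\circ\mathrm N$, so *the two operators of $\delta'$ commute.*

We give each index $i$ a type from the table below. The type specifies a subalgebra $L_i\subset B_i$ and a depth-zero representation $\rho_i$ of a group $K_i$. We take $K_i=L_i^\times$, except in type $\delta'$, where $K_i=\varpi^{\mathbb Z}\mathrm{GL}_2(\mathcal O)$. Put
$$Q_i=\{\chi\in Q:\rho_i\otimes(\chi\circ\mathrm N)\cong\rho_i\}.$$

| type | $L_i$ | $\rho_i$ | $Q_i$ | $\rho_i(-1)$ |
|---|---|---|---|---|
| $i=\alpha$ | diagonal $F\times F$ | $(s,t)\mapsto a(s)$ | $1$ | $a(-1)$ |
| $i=\beta$ | diagonal $F\times F$ | $(s,t)\mapsto b(s)$ | $1$ | $b(-1)$ |
| $a$ | $E_a$ | a tame character | $\langle a\rangle$ | either sign |
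| $b$ | $E_b$ | a tame character | $\langle b\rangle$ | either sign |
| $\mathbf 1$ | $\mathbb D$ | trivial | $1$ | $1$ |
| $\delta$ | $\mathbb D$ | $\delta$ | $Q$ | $\varepsilon$ |
| $\delta'$ | $M_2(F)$ | $\delta'$ | $Q$ | $\varepsilon$ |

Types $a$ and $b$ are available whether or not $i\in\xi$.

### 5.3. A criterion

**Proposition 5.1.** *Suppose that the following conditions hold.*

- **(i)** *The span of the $\gamma_i$ with $L_i$ noncommutative contains no roots other than these $\pm\gamma_i$.*
- **(ii)** *The sign vector $(\rho_i(-1))_i$, read as a binary word, lies in $C^\perp$.*
- **(iii)** *$(C^\perp\otimes Q)\cap\prod_iQ_i=1$ inside $Q^{\mathcal I}$.*
- **(iv)** *There are words $c_a\ni\alpha$ and $c_b\ni\beta$ in $C^\perp$ such that $a\in Q_i$ for $i\in c_a\setminus\{\alpha\}$, $b\in Q_i$ for $i\in c_b\setminus\{\beta\}$, and $c_a\cap c_b$ contains an odd number of indices of type $\delta$.*

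*Then $M$ has a representation $\sigma$ satisfying the hypotheses of Lemma 3.1.*

We use Yu's construction in the following form ([Yu]; see also [Fi, Theorem 3.1]).

**(Y)** Let $M^0\subsetneq\dots\subsetneq M^d=M$ be a tame twisted Levi sequence with $Z(M^0)/Z(M)$ anisotropic. Let $K^0$ be the stabilizer in $M^0$ of a vertex $[x]$ of its reduced building. For $j<d$, let $\phi_j$ be an $M^{j+1}$-generic character of $M^j$ of depth $r_j$, with $0<r_0<\dots<r_{d-1}$.

Then there is a pro-$p$ group $J_+$ normalized by $K^0$, with $K^0\cap J_+\subset M^0_{x,0+}$. There is also a representation $\kappa$ of $J=K^0J_+$ on which $Z(M)$ acts by $\prod\phi_j$. For every irreducible representation $\rho$ of $K^0/M^0_{x,0+}$ that is cuspidal on the parahoric subgroup, $\text{c-Ind}_J^M(\rho\otimes\kappa)$ is irreducible and supercuspidal. Here $\rho$ is extended trivially across $J_+$.

*Proof of Proposition 5.1.*

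**Step 1: the twisted Levi sequence.** List the indices of types $a$ and $b$ as $i_1,\dots,i_d$. Let $M^j$ be the centralizer in $M$ of the tori $L^1_{i_{j+1}},\dots,L^1_{i_d}$. By (i),
$$M^0=\Big(\prod_iL_i^1\Big)\Big/C\ \subset\ H_\xi.$$
This group has a maximal torus that splits over the tame extension $E_aE_b$. The quotient $Z(M^0)/Z(M)$ is anisotropic.

Fix $j<d$ and put $i=i_{j+1}$. Let $\gamma$ be a root of the $i$-th factor of $H_\xi$ with respect to this torus. It is a root of $M^{j+1}$, and the roots of $M^j$ are exactly the roots of $M^{j+1}$ orthogonal to it. Galois acts on $\gamma$ through the quadratic character of $L_i$. So $\gamma$ defines an $F$-homomorphism $M^j\to L_i^1$.

Let $\phi_j$ be its composite with a character of $L_i^1$ of depth $r_j$, choosing the depths positive and increasing. Then $\phi_j$ is trivial on $A(F)$. At depth $r_j$ it is represented by $c\,d\gamma$, with $\operatorname{val}c=-r_j$.

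If $\gamma'$ is a root of $M^{j+1}$ but not of $M^j$, then $\langle\gamma,\gamma'^\vee\rangle\in\{\pm1,\pm2\}$ is a unit. This is Yu's genericity condition GE1.

By [Yu, Lemma 8.1], the other condition GE2 follows if $p$ is not a torsion prime for the dual root datum of $M^{j+1}$. This holds for two reasons. First, $M$ has only classical factors: it has type $D_6$ in $E_8$ and type $D_4A_1$ in $E_7$. Second, the torsion of the character lattice modulo the root lattice of a Levi subgroup embeds in $X^*(Z(G))$, which is a 2-group.

**Step 2: the depth-zero representation.** Lift $C$ to a direct summand of $\mathbb Z^{\mathcal I}$. It defines a split subtorus $Z_C\subset\mathbb G_m^{\mathcal I}$, which is a direct factor and has 2-torsion $C$. Thus $M^0$ embeds in
$$\widetilde M^0=\Big(\prod_i L_i^\times\Big)\Big/Z_C.$$
By Hilbert 90, $\prod L_i^\times\to\widetilde M^0$ is surjective on $F$-points.

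The central character of $\boxtimes_i\rho_i$ is tame. By (ii) it is trivial on $C$, so its restriction to $Z_C(F)$ is the square of a tame character. After twisting each $\rho_i$ by a suitable tame character composed with $\mathrm N$, we may therefore assume that $\boxtimes\rho_i$ is trivial on $Z_C(F)$. These twists do not change the groups $Q_i$, the operators of §5.2, or the restrictions to $L_i^1$.

Let $K^0$ be the preimage of $\prod K_i/F^\times$ under $M^0(F)\to\prod L_i^\times/F^\times$. It is the stabilizer of a vertex $[x]$. Through $\widetilde M^0$, the representation $\boxtimes\rho_i$ restricts to a representation $\rho$ of $K^0$.

The representation $\rho$ is trivial on $M^0_{x,0+}$, since all the $\rho_i$ have depth zero. It is cuspidal on the parahoric subgroup, since the only isotropic simple factors of $M^0$ have type $\delta'$. By the table,
$$\rho(\alpha^\vee(t))=a(t),\qquad\rho(\beta^\vee(t))=b(t).\tag{7}$$

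**Step 3: irreducibility.** The isogeny $M^0\to\prod L_i^\times/\mathbb G_m$ has kernel $\mu_2^{\mathcal I}/C$. Its connecting map in Galois cohomology is induced by the norms. So the image of $K^0$ is $K'/(F^\times)^{\mathcal I}$, where
$$K'=\Big\{(h_i)\in\prod K_i:\ \prod_i\chi_i(\mathrm Nh_i)=1\ \text{ for all }(\chi_i)\in C^\perp\otimes Q\Big\}.\tag{8}$$

By Clifford theory, $\dim\operatorname{End}_{K'}(\boxtimes\rho_i)$ is the number of characters of $(\prod K_i)/K'$ that fix $\boxtimes\rho_i$ under twisting. By (iii) this number is one. The groups $K^0$ and $K'$ act by the same operators up to scalars, so $\rho$ is irreducible.

**Step 4: the operators.** Let $h\in K^0$ have image $(h_i)$. If $h_\alpha=\operatorname{diag}(s,t)$, then $\alpha(h)=s/t$, which equals $\mathrm Nh_\alpha$ modulo squares. Applying (8) to $c_a\otimes a$ gives
$$a(\alpha(h))=\prod_{i\in c_a\setminus\{\alpha\}}a(\mathrm Nh_i).$$

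So the tensor product of the $(a\circ\mathrm N)$-operators at the indices in $c_a\setminus\{\alpha\}$ is an $(a\circ\alpha)$-operator $U_a$ on $\rho$. Define $U_b$ in the same way from $c_b$. Every index in $c_a\cap c_b$ has type $\delta$ or $\delta'$. By §5.2 and (iv), $U_aU_b=-U_bU_a$.

Put $\sigma=\text{c-Ind}_J^M(\rho\otimes\kappa)$. By (Y) and (7), it is irreducible and supercuspidal, with the required central character. Since $p$ is odd, quadratic characters are trivial on $J_+$. Therefore
$$f\mapsto(a\circ\alpha)\cdot(U_a\otimes1)f,\qquad f\mapsto(b\circ\beta)\cdot(U_b\otimes1)f$$
are an $(a\circ\alpha)$-operator and a $(b\circ\beta)$-operator on $\sigma$. They anticommute. ∎

It remains to give the data for each group.

### 5.4. Type $E_8$

The construction of the $E_8$ lattice from the extended Hamming code [CS] gives eight orthogonal roots. They are indexed by the points $v_1v_2v_3$ of $\mathbb F_2^3$, and $C=C^\perp$ is the space of affine functions. Assign types as follows.

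| index | 100 | 010 | 111 | 110 | 101 | 001 | 011 | 000 |
|---|---|---|---|---|---|---|---|---|
| type | $\alpha$ | $\beta$ | $\delta$ | $\delta'$ | $a$ | $a$ | $b$ | $b$ |

Take $\xi=v_3$, $c_a=v_1$ and $c_b=v_2$. We check the four conditions.

(i) In a simply laced system, two orthogonal roots span no further roots.

(ii) The signs are prescribed only at $100,010,111,110$. These points are affinely independent, so the prescribed values extend to an affine function. Choose the other four signs accordingly.

(iii) An element of the intersection has the form $(a^{f(i)}b^{f'(i)})_i$ with $f,f'$ affine. The function $f$ vanishes at $100,010,011,000$, and $f'$ vanishes at $100,010,101,001$. Both sets are affinely independent, so $f=f'=0$.

(iv) The conditions on the $Q_i$ are read from the table. The intersection $c_a\cap c_b=\{111,110\}$ contains exactly one index of type $\delta$.

### 5.5. Type $E_7$

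The roots of $E_8$ orthogonal to $\gamma_{110}$ generate the simply connected group of type $E_7$. Delete the index $110$ and keep all the other data.

Now $C$ consists of the affine functions vanishing at $110$, so it still contains $\xi$. The code $C^\perp$ consists of the restrictions of all affine functions. The verifications of (i)–(iv) carry over, with $c_a\cap c_b=\{111\}$.

### 5.6. Spin groups

Let $N=4r$ or $N=4r-1$, with $r\ge3$. We take roots arranged in $r$ blocks. The $j$-th block is $\{e_{2j-1}\pm e_{2j}\}$, except that for odd $N$ the last block is the single short root $e_{2r-1}$.

The coroot lattice consists of the integer vectors with even sum. So $C$ consists of the unions of an even number of blocks. Hence $C^\perp$ consists of the words having the same parity on every block.

Give the last block the types $(\delta,\mathbf 1)$ if $N$ is even, and the type $\delta$ if $N$ is odd. Give the other blocks the following types.

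- If $r\ge4$: the first block has types $(\alpha,b)$, the second $(a,\beta)$, and the rest $(a,b)$.
- If $r=3$: the first block has types $(\alpha,\beta)$ and the second $(a,b)$.

Let $\xi$ be the union of the last two blocks.

(i) The last block spans a root system of type $D_2$ in $D_{2r}$, or of type $B_1$ in $B_{2r-1}$.

(ii) We need the product of the signs to be $\varepsilon$ on every block. This holds on the last block, and it can be arranged on any block with an index of type $a$ or $b$. The only remaining block is $(\alpha,\beta)$ when $r=3$. There the product is $ab(-1)=1$, which equals $\varepsilon$ when $q\equiv3\pmod4$.

(iii) Let $(\chi_i)$ lie in the intersection. The product of the $\chi_i$ over a block is a character $\chi$ that does not depend on the block. The block of $\alpha$ gives $\chi\in\langle b\rangle$, and the block of $\beta$ gives $\chi\in\langle a\rangle$. So $\chi=1$. In each two-element block the two groups $Q_i$ intersect trivially. Hence all $\chi_i=1$.

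(iv) Let $c_a$ consist of the indices of types $\alpha,a,\delta$, and $c_b$ of those of types $\beta,b,\delta$. Each meets every block exactly once, so each lies in $C^\perp$. Their intersection is the single index of type $\delta$.

Proposition 5.1 and Lemma 3.1 now prove Theorem A. ∎

## 6. Proof of Theorem C

By (2), it suffices to verify one of the conditions of Proposition 2.1. We may take $M$ standard.

**Reductions.** Suppose all simple factors of $M$ have type $A$. Then $\sigma$ is generic for some Whittaker datum, because this holds for supercuspidal representations of products of special linear groups. By heredity and uniqueness of Whittaker models [Rod], $I(\sigma)$ has a generic constituent of multiplicity one.

If $M$ has corank at most one, then $|W_\sigma|\le2$. If $M$ has type $D_4$ in $E_6$, then $N_G(M)/M\cong S_3$ [Ho]. In both cases $H^2(W_\sigma,\mathbb C^\times)=0$.

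Inspection of the Dynkin diagrams leaves two cases: $G$ has type $C_n$, or $M$ has type $B_2=C_2$ in $B_4$ or $F_4$. In both, $M$ has exactly one factor of type $C_m$ with $m\ge2$, and its other factors have type $A$. We show that $\sigma$ extends to $N_\sigma$.

**A multiplicity-one model.** Fix a pinning of $G$. Let $U$ be the product of the standard maximal unipotent subgroups of the type $A$ factors of $M$. Let $\psi$ be the generic character of $U$ defined by the pinning and an additive character of $F$. We claim that
$$\dim\operatorname{Hom}_{\mathrm{Sp}_{2m}(F)\times U}(\sigma,\pi_0\boxtimes\psi)=1\tag{9}$$
for some irreducible representation $\pi_0$ of $\mathrm{Sp}_{2m}(F)$.

For $G=\mathrm{Sp}_{2n}$ we have $M=\mathrm{Sp}_{2m}\times\prod\mathrm{GL}_{n_j}$, and (9) is clear.

In the other cases $Z=Z(M)$ is a split torus. This is automatic for adjoint $G$. For $\mathrm{Spin}_9$ it holds because the weight lattice meets the span of $e_3,e_4$ in the root lattice of $B_2$.

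Every homomorphism $\mu_l\to Z$ extends to $\mathbb G_m$. So the simply connected covering of $M_{\rm der}$ extends to a homomorphism
$$\mathrm{GSp}_{2m}\times\prod\mathrm{GL}_{n_j}\times Z\to M.$$
This is surjective on $F$-points, because its image contains $Z(F)$ and maps onto $M_{\rm ad}(F)$. Thus $\sigma$ pulls back to an irreducible tensor product. The $\mathrm{GL}$ factors are supercuspidal and have unique Whittaker models. The $\mathrm{GSp}$ factor restricts to $\mathrm{Sp}_{2m}(F)$ without multiplicities [AP1, Theorem 1.4]. This proves (9).

**Normalized operators.** Identify $W_\sigma$ with a group of Weyl elements preserving the set of simple roots of $M$. The Tits lifts $n(w)$ preserve the pinning of $M$ [Sp, 9.3.5]. So they centralize the $C_m$ factor and preserve $(U,\psi)$.

Let $\Lambda$ span the space in (9). For $w\in W_\sigma$ there is then a unique operator $T_w$ with
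$$T_w\sigma(h)T_w^{-1}=\sigma(n(w)\,h\,n(w)^{-1}),\qquad\Lambda T_w=\Lambda.$$

By [LS, Lemma 2.1.A], $n(v)n(w)=t(v,w)\,n(vw)$, where
$$t(v,w)=\prod_{\gamma>0,\ v^{-1}\gamma<0,\ (vw)^{-1}\gamma>0}\gamma^\vee(-1).$$
This element of $T$ preserves the pinning of $M$, so it is central in $M$. Uniqueness now gives $T_vT_w=T_{vw}$.

**Removing the Tits cocycle.** Only roots outside $M$ occur in the product above. Group these roots into classes $\mathfrak c$ according to their restriction to $Z(M)^\circ$. All roots in a class have the same sign.

The cocharacter $h_{\mathfrak c}=\sum_{\gamma\in\mathfrak c}\gamma^\vee$ is invariant under the Weyl group of $M$, so it is central in $M$. Let $\omega$ be the central character of $\sigma$, and put
$$\Psi=\{\mathfrak c:\omega(h_{\mathfrak c}(-1))=-1\},\qquad\ell(w)=\#\{\mathfrak c\in\Psi:\mathfrak c>0,\ w^{-1}\mathfrak c<0\}.$$

The set $\Psi$ is stable under $W_\sigma$ and under negation. Counting sign changes gives
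$$\ell(v)+\ell(w)-\ell(vw)=2\,\#\{\mathfrak c\in\Psi:\mathfrak c>0,\ v^{-1}\mathfrak c<0,\ (vw)^{-1}\mathfrak c>0\}.$$
Hence $\omega(t(v,w))=(\sqrt{-1})^{\ell(v)+\ell(w)-\ell(vw)}$. It follows that
$$h\,n(w)\longmapsto(\sqrt{-1})^{\ell(w)}\,\sigma(h)\,T_w$$
is a representation of $N_\sigma$ extending $\sigma$. ∎

## References

- [ABPS1] A.-M. Aubert, P. Baum, R. Plymen, M. Solleveld, *Geometric structure and the local Langlands conjecture*, arXiv:1211.0180. See also *Geometric structure in smooth dual and local Langlands conjecture*, Jpn. J. Math. 9 (2014).
- [ABPS2] Same authors, *Conjectures about p-adic groups and their noncommutative geometry*, Contemp. Math. 691 (2017).
- [ABPS3] Same authors, *Hecke algebras for inner forms of p-adic special linear groups*, arXiv:1406.6861.
- [ABPS4] Same authors, *The principal series of p-adic groups with disconnected centre*, arXiv:1409.8110.
- [AFO] J. Adler, J. Fintzen, K. Ohara, *A depth-zero principal-series block whose Hecke algebra has a non-trivial two-cocycle*, arXiv:2510.07391.
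- [AMS] A.-M. Aubert, A. Moussaoui, M. Solleveld, *Affine Hecke algebras for classical p-adic groups*, preprint (2022).
- [AP1] J. Adler, D. Prasad, *On certain multiplicity one theorems*, Israel J. Math. 153 (2006).
- [AP2] J. Adler, D. Prasad, *Multiplicity upon restriction to the derived subgroup*, Pacific J. Math. 301 (2019).
- [Ar] J. Arthur, *On elliptic tempered characters*, Acta Math. 171 (1993).
- [AuP] A.-M. Aubert, R. Plymen, *A twisted Hecke algebra, then and now, and a Klein bottle of tempered representations*, arXiv:2603.03027.
- [AX] A.-M. Aubert, Y. Xu, *Hecke algebras for p-adic reductive groups and Local Langlands Correspondence for Bernstein blocks*, arXiv:2202.01305.
- [BHK] C. Bushnell, G. Henniart, P. Kutzko, *Types and explicit Plancherel formulæ for reductive p-adic groups*, Clay Math. Proc. 13 (2011).
- [CS] J. Conway, N. Sloane, *Sphere Packings, Lattices and Groups*, Springer.
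- [DL] P. Deligne, G. Lusztig, *Representations of reductive groups over finite fields*, Ann. of Math. 103 (1976).
- [Fi] J. Fintzen, *On the construction of tame supercuspidal representations*, Compos. Math. 157 (2021).
- [Fu] A. Fujii, *Parametrization of supercuspidal representations of depth zero for some simple adjoint groups*, arXiv preprint (April 2025).
- [He] V. Heiermann, *Opérateurs d'entrelacement et algèbres de Hecke avec paramètres d'un groupe réductif p-adique: le cas des groupes classiques*, Selecta Math. 17 (2011).
- [Ho] R. Howlett, *Normalizers of parabolic subgroups of reflection groups*, J. London Math. Soc. 21 (1980).
- [Ke] D. Keys, *L-indistinguishability and R-groups for quasi-split groups: unitary groups in even dimension*, Ann. Sci. ÉNS 20 (1987).
- [LL] J.-P. Labesse, R. Langlands, *L-indistinguishability for SL(2)*, Canad. J. Math. 31 (1979).
- [LS] R. Langlands, D. Shelstad, *On the definition of transfer factors*, Math. Ann. 278 (1987).
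- [Mo1] L. Morris, *Tamely ramified intertwining algebras*, Invent. Math. 114 (1993).
- [Mo2] L. Morris, *Level zero G-types*, Compos. Math. 118 (1999).
- [MP] A. Moy, G. Prasad, *Jacquet functors and unrefined minimal K-types*, Comment. Math. Helv. 71 (1996).
- [Pi] M. Pimsner, *KK-groups of crossed products by groups acting on trees*, Invent. Math. 86 (1986).
- [Ro] A. Roche, *Types and Hecke algebras for principal series representations of split reductive p-adic groups*, Ann. Sci. ÉNS 31 (1998).
- [Rod] F. Rodier, *Whittaker models for admissible representations of reductive p-adic split groups*, Proc. Sympos. Pure Math. 26 (1973).
- [So1] M. Solleveld, *Endomorphism algebras and Hecke algebras for reductive p-adic groups*, J. Algebra 606 (2022); corrected version arXiv:2005.07899.
- [So2] M. Solleveld, *Topological K-theory of affine Hecke algebras*, Ann. K-Theory 3 (2018).
- [Sp] T. Springer, *Linear Algebraic Groups*, 2nd ed., Birkhäuser (1998).
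- [Yu] J.-K. Yu, *Construction of tame supercuspidal representations*, J. Amer. Math. Soc. 14 (2001).
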